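\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
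\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\title[Half-turns and Alexander roots]{Half-turns in the $q$-modular group and absolute continuity of Alexander roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the limiting distribution of the roots of the Alexander polynomial of a random positive $3$-braid is absolutely continuous on the arc of the unit circle where the Burau representation is hyperbolic, as conjectured by Dunfield and Tiozzo. On this arc the braid acts on the hyperbolic plane through the $q$-deformed modular group, and the roots are governed by the parameters at which it is a half-turn. The proof applies to one-parameter families of random products in $\SL_2(\R)$ wherever the entropy exceeds the Lyapunov exponent. It includes a dimension formula for Furstenberg measures under a weak separation hypothesis. As a second application, we treat the density of states of the Anderson--Bernoulli model with rational coupling.
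\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent\textbf{Context and motivations.}
Let $w_n$ be a braid word whose $n$ letters are drawn independently and uniformly from $\{\sigma_1,\sigma_2\}$. Let $\nu_{w_n}$ be the normalized counting measure on the roots of the Alexander polynomial of its closure. Following an observation of Dehornoy \cite{De}, Dunfield and Tiozzo \cite{DT} studied these measures. Their most surprising results concern the arc
$$\mathcal A_L=\{t=e^{i\vartheta} : |\vartheta-\pi|<\pi/3\}.$$
There the Burau matrix of $w_n$ grows exponentially, and yet the closed arc asymptotically carries at least $(7-3\sqrt5)/12$ of the roots. They also prove that, on an open set containing $\mathcal A_L$, the measures $\nu_{w_n}$ converge almost surely to
$$\nu_{\rm bif}=\tfrac1{2\pi}\Delta\max\big(\lambda(t),\log^+|t|\big),$$
where $\lambda$ is the Lyapunov exponent of the Burau representation. This is a bifurcation measure in the spirit of Deroin--Dujardin \cite{DD}. Part (C2) of the main conjecture of \cite{DT} predicts that the limit is absolutely continuous on $\mathcal A_L$.

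General theory gives only H\"older regularity \cite{LP}. Each letter takes two values, so there is no continuous random variable to integrate over. The same obstacle appears for the density of states of the Anderson--Bernoulli model. That measure has a singular part at large coupling \cite{CKM}, and Bourgain \cite{Bo} proved its regularity in the bulk for special small algebraic couplings.

Our setting is related to the geometry of the $q$-rationals of Morier-Genoud and Ovsienko \cite{MGO}, as developed by Jouteur, Paris-Romaskevich and Thomas \cite{JPT} after Bapat--Becker--Licata \cite{BBL}; see \cite{El} for complex $q$. In \cite{JPT}, with $q>0$, a rational number is an object of the hyperbolic plane moved by the deformed modular group. Two rationals are compared through the half-turn exchanging them and through their $q$-Farey determinants, which have positive coefficients. We use this positivity to bound the Lyapunov exponent for $q=-t$ on the unit circle.

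There, a braid has zero trace exactly when it is a half-turn. A long word becomes a half-turn by folding back on itself at one place: a determinant between two deformed numbers, read forwards and backwards from the fold, vanishes. The position of the zero is thus a sum of \emph{two independent} contributions. Each of them may well be singular, but we show that their sum is regular when both have dimension larger than $\frac12$. Positivity provides this dimension bound on the whole arc.

\medskip
\noindent\textbf{Summary and results.}
Our main result is the following.

\begin{introthm}[Theorem \ref{Thm:braids}]
The restriction of $\nu_{\rm bif}$ to $\mathcal A_L$ is absolutely continuous with respect to arc length.
\end{introthm}

This settles the absolute continuity assertion of (C2). We do not address the value of the total mass of $\mathcal A_L$, nor the other parts of the conjecture.

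In Section \ref{Sec:geometry} we rewrite the Burau representation as a real family of the following kind. A \emph{family} is a finite set of matrices in $\SL_2(\Q[y^{\pm1}])$, indexed by letters with positive probabilities. We write $A(w)$ for the product associated to a word, $A_z(w)$ for its value at $z\in\C^*$, and $w_n$ for a random word of length $n$. Put
$$L(z)=\lim\tfrac1n\E\log\|A_z(w_n)\|,\qquad \m=\tfrac1{2\pi}\Delta L,\qquad h=\lim\tfrac1nH(\pm A(w_n)),$$
where $H$ is Shannon entropy. We fix an open interval $I\subset\R^*$ on which the family is \emph{non-elementary}: the semigroup it generates is unbounded and preserves no finite subset of $\RP$.

\begin{introthm}[Theorem \ref{Thm:general}]
The restriction of $\m$ to $\{y\in I: L(y)<h\}$ is absolutely continuous.
\end{introthm}

Section \ref{Sec:fixed} collects tools for a fixed parameter $y\in I$. In Section \ref{Sec:dimension} we compute the dimension of the Furstenberg measure $\nu_y$.

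\begin{introthm}[Corollary \ref{Coro:dimension}]
For $y\in I$ outside a set of Hausdorff dimension zero, $\dim\nu_y=\min\big(1,h/2L(y)\big)$.
\end{introthm}

Hochman and Solomyak \cite{HS} proved this formula under exponential separation. For families such as ours that hypothesis is not known at typical parameters; compare \cite{KR}. We show that separation $\exp(-n^{1.6})$ is both typical and sufficient. The idea of gathering entropy from many blocks at one scale comes from Breuillard--Varj\'u \cite{BV} and Kittle--Kogler \cite{KK}. We combine it with the spectral gap theorem of Li \cite{Li}.

Section \ref{Sec:sums} shows that the sum of two Furstenberg measures of dimension larger than $\frac12$ is smooth in a quantitative sense. This uses Kaufman's proof of Marstrand's theorem \cite{Ka}. Averaging over a slope produced by the dynamics goes back to \cite{NPS}, and linearization combined with a spectral gap is used for Fourier decay in \cite{Li,AHW}.

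In Section \ref{Sec:half-turns} we locate the half-turns and prove Theorem B. The avalanche principle \cite{GS} and the elimination of double resonances \cite{BG,JZ} are borrowed from localization theory. Section \ref{Sec:examples} contains the two applications.

\medskip
\noindent\textbf{Notation.}
\begin{itemize}
\item On the projective line, $\dist(v,v')=|\det(v,v')|/(\|v\|\|v'\|)$. Points of $\RP$ are represented by unit vectors. The \emph{slope} of $v$ is $v_2/v_1$.
\item For $g\in\SL_2(\R)$, $\se(g)$ is the direction of the long axis of the image of the unit circle. We have $\dist(gv,\se(g))\le(\|g\|\|gv\|)^{-1}$ for unit $v$.
\item $H(\nu,r)$ is the entropy of a measure $\nu$ on $\RP$ for a partition into equal arcs of length comparable to $r$.
\item The positive constants $C,c$ may change from line to line.
\end{itemize}

\section{From braids to the deformed modular group}\label{Sec:geometry}

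We describe the action of $3$-braids on the hyperbolic plane for $t\in\mathcal A_L$.

\subsection{A real model}
Put $q=-t$. The deformed modular group is generated by $T_q=\left(\begin{smallmatrix}q&1\\0&1\end{smallmatrix}\right)$ and $S_q=\left(\begin{smallmatrix}0&-1\\q&0\end{smallmatrix}\right)$, and the reduced Burau representation is
$$B_q(\sigma_1)=T_q,\qquad B_q(\sigma_2)=-q^{-1}S_qT_qS_q=\begin{pmatrix}1&0\\-q&q\end{pmatrix}.$$
With $\mathsf c=\frac14(y+\frac3y)$ and $\mathsf s=\frac12(y-\frac3y)$, so that $4\mathsf c^2-\mathsf s^2=3$, define the \emph{braid family}
\begin{equation}\label{Eq:model}
A(\sigma_1)=\begin{pmatrix}\mathsf c&\frac{1+\mathsf s}2\\ -\frac{1-\mathsf s}2&\mathsf c\end{pmatrix},\qquad
A(\sigma_2)=\begin{pmatrix}\mathsf c&\frac{1-\mathsf s}2\\ -\frac{1+\mathsf s}2&\mathsf c\end{pmatrix}.
\end{equation}
Both matrices have determinant $1$, and at $y=3$ they are the Burau matrices at $q=1$. The relation $q=e^{i\theta}$, $\mathsf c=\cos(\theta/2)$ identifies $\theta\in(0,\pi/3)$ with $y\in(\sqrt3,3)$. It extends biholomorphically near each of these points.

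\begin{lemma}\label{Lem:model}
For $y$ in a complex neighborhood of $(\sqrt3,3)$, the pair $A_y(\sigma_i)$ is conjugate to the pair $q^{-1/2}B_q(\sigma_i)$. The braid family is non-elementary on $(\sqrt3,3)$.
\end{lemma}

\begin{proof}
In both pairs the generators have trace $2\mathsf c$ and their product has trace $1$. The commutator then has trace $2+\mathsf s^2\neq2$, so both pairs are irreducible, hence conjugate.

For real $y$, the generators are rotations of angle $\theta$ with distinct centers. Since $A_y(\sigma_1\sigma_2)^3=-\Id$, they generate projectively a group, which is therefore unbounded. A finite invariant subset of $\RP$ would have at most two points, and a rotation of angle $\theta$ preserves no such set.
\end{proof}

\begin{Remark}
The funnel of the deformed modular surface of \cite{JPT} has become a cone point of angle $\theta$. A rational $x$ is now a point $[x]$ of the hyperbolic plane, with $[\infty]$ the center of $A_y(\sigma_1)$. If $\tr A_y(w)=0$, then $w$ is a half-turn exchanging $[\infty]$ and $[w\cdot\infty]$. For a positive word of length $n$, the Alexander polynomial is a multiple of $\tr A_y(w)-2\cos(n\theta/2)$. The second term is bounded on the arc, which explains why half-turns govern the roots.
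\end{Remark}

\subsection{Positivity and growth}

\begin{lemma}\label{Lem:positivity}
For the braid family, $L(y)\le L(3)$ for all $y\in(\sqrt3,3)$.
\end{lemma}

\begin{proof}
Up to a sign and a power of $q$, each entry of $B_q(w)$ is a $q$-Farey determinant between one of $w\cdot\infty$, $w\cdot0$ and one of $\infty$, $0$. Hence its coefficients have constant sign \cite{MGO}, \cite[\S4.1]{JPT}; this is also proved in \cite{DT}. For $|q|=1$, each entry is thus bounded in modulus by its modulus at $q=1$. Lemma \ref{Lem:model} concludes.
\end{proof}

\section{Random products at a fixed parameter}\label{Sec:fixed}

In this section and the next two, $w_n=g_1\cdots g_n$ is a product of i.i.d.\ matrices of $\SL_2(\R)$ with a non-elementary, finitely supported law. Let $L>0$ be its Lyapunov exponent, $h$ its entropy in $\PSL_2(\R)$, and $\nu$ its unique stationary measure on $\RP$. If $x'$ has law $\nu$ and is independent of $w_n$, then $w_nx'$ has law $\nu$.

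\subsection{Known results}
Uniformly in unit vectors $u,v$, and for some $\kappa>0$,
\begin{gather}
\Prob\big(|\log\|w_nv\|-nL|>t\big)\le Ce^{-t^2/(Cn)},\quad\text{and likewise for }\|w_n\|,\label{Eq:LD}\\
\Prob\big(|\langle u,w_nv\rangle|\le\rho\|w_nv\|\big)\le C(\rho^\kappa+e^{-cn}),\qquad \nu(B(v,\rho))\le C\rho^\kappa.\label{Eq:ball}
\end{gather}
The first estimate is Azuma's inequality, applied to Le Page's decomposition of $\log\|w_nv\|-nL$ into a martingale with bounded increments and a bounded term. The second is the H\"older regularity of $\nu$. See \cite{BL,BQ}.

The measure $\nu$ is exact dimensional \cite{HS}, so $H(\nu,r)/\log(1/r)\to d:=\dim\nu$. By \eqref{Eq:LD}, with probability tending to $1$,
\begin{equation}\label{Eq:shadow}
\|w_n\|=e^{Ln+o(n)},\qquad\dist(w_nx',\se(w_n))\le e^{-2Ln+o(n)}.
\end{equation}
Hence $H(\nu,e^{-2Ln})\le H(\pm w_n)+o(n)$, which gives the classical bound
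\begin{equation}\label{Eq:upper}
2Ld\le h.
\end{equation}

Finally, we use the spectral gap theorem of Li \cite{Li} in the following form. There is $t_0$ such that, for all $|t|\ge t_0$, all $n$ and all Lipschitz functions $f$ on $\RP$,
\begin{equation}\label{Eq:Li}
\big|\E\big[e^{it\log\|w_nv\|}f(w_nv)\big]\big|\le C|t|^2e^{-cn}\|f\|_{\rm Lip}.
\end{equation}

\subsection{Random dilations}

\begin{lemma}\label{Lem:slope}
There is $c_0>0$ such that, for every non-zero quadratic form $Q$, every $v\ne0$ and every $b\in\R$:
\begin{enumerate}
\item[(i)] $\Prob\big(|Q(w_nv)|\le\rho\|Q\|\|w_nv\|^2\big)\le C(\rho^{\kappa/2}+e^{-cn})$ for $\rho>0$;
\item[(ii)] $\Prob\big(\big|\log|Q(w_nv)|-b\big|\le\rho\big)\le C\rho$ for $e^{-c_0n}\le\rho\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize $\|Q\|=\|v\|=1$. The directions where $|Q|\le\rho$ lie in two arcs of length $C\sqrt\rho$, so (i) follows from \eqref{Eq:ball}.

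For (ii), put $\rho'=\rho^{2/\kappa}$. Let $\chi$ be a cutoff on $\RP$, equal to $0$ where $|Q|\le\rho'$ and to $1$ where $|Q|\ge2\rho'$, with Lipschitz norm at most $C/\rho'$. By (i), inserting $\chi(w_nv)$ changes the probability by at most $C\rho$. By Esseen's inequality, what remains is at most
$$C\rho\int_{|t|\le1/\rho}\big|\E\big[e^{2it\log\|w_nv\|}f_t(w_nv)\big]\big|\,dt,\qquad f_t=\chi e^{it\log|Q|}.$$
The integrand is at most $1$. For $|t|\ge t_0$ it is at most $C\rho^{-C}e^{-cn}$ by \eqref{Eq:Li}. So the integral is bounded if $c_0$ is small.
\end{proof}

\subsection{Poisson integrals}
We measure dimension by the growth of harmonic functions along the walk. For a probability measure $\lambda$ on $\RP$, put
$$u_\lambda(g)=\int\|g^{-1}v\|^{-2}d\lambda(v),\qquad P_r\lambda(x)=\int\frac{r\,d\lambda(v)}{r^2+\dist(x,v)^2}\quad(0<r\le1).$$
These have three elementary properties.
\begin{enumerate}
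\item[(P1)] We have $|\log u_\lambda(g)|\le2\log\|g\|$ and $u_\lambda(gg')=u_\lambda(g)u_{\lambda_g}(g')$. Here $\lambda_g$ is the image under $g^{-1}$ of the probability measure $\|g^{-1}v\|^{-2}d\lambda(v)/u_\lambda(g)$.
\item[(P2)] If $\|g\|\le Kr^{-1/2}$ and $\|gv\|\ge K^{-1}r^{-1/2}$ for a unit vector $v$, then
$$|\log u_\lambda(g)-\log P_r\lambda(gv)|\le C(1+\log K).$$
Indeed $u_\lambda(g)$ is comparable to $P_{r'}\lambda(\se(g))$ with $r'=\|g\|^{-2}$, and both $(r'/r)^{\pm1}$ and $\dist(gv,\se(g))/r$ are at most $K^2$.
\item[(P3)] We have $P_r\lambda(x)\ge\lambda(B(x,r))/2r$. For a partition into arcs $J$ of length comparable to $r$, there are numbers $p_J$ with $\sum p_J\le C$ and $P_r\lambda\le p_J/r$ on $J$. One can take $p_J=C\int_JP_r\lambda$.
\end{enumerate}

\begin{lemma}\label{Lem:Poisson}
Put $\gamma=2L(1-d)$ and let $\eps>0$. With constants depending on $\eps$:
\begin{enumerate}
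\item[(i)] $\Prob\big(\log u_\lambda(w_n)>(\gamma+\eps)n\big)\le Ce^{-cn}$, uniformly in $\lambda$;
\item[(ii)] $\E\log u_\nu(w_n)\ge(\gamma-o(1))n$;
\item[(iii)] $\nu\{x:\nu(B(x,r))>r^{d-\eps}\}\le Cr^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=e^{-2Ln}$. By (P1), (P2) and \eqref{Eq:LD}, we have $\E\log u_\lambda(w_n)=\int\log P_r\lambda\,d\nu+o(n)$, uniformly in $\lambda$. By (P3) and Gibbs' inequality, the integral is at most $\log(1/r)-H(\nu,r)+C$. For $\lambda=\nu$ it is at least $\log(1/r)-H(\nu,r)-C$, which gives (ii).

Fix $n_0$ with $\sup_\lambda\E\log u_\lambda(w_{n_0})\le(\gamma+\eps/2)n_0$. By (P1), Azuma's inequality applies to blocks of length $n_0$ and gives (i).

Finally, if $x=w_nx'$ satisfies $\nu(B(x,r))>r^{d-\eps}$, then $\log P_r\nu(x)\ge(\gamma+2L\eps)n-C$. By (P2), \eqref{Eq:LD} and (i), this has exponentially small probability. This proves (iii) for $r=e^{-2Ln}$, hence for all $r$.
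\end{proof}

\section{Dimension under weak separation}\label{Sec:dimension}

We first show that distinct products are typically not too close. We then show that the resulting weak bound determines the dimension.

\subsection{Separation}

\begin{lemma}\label{Lem:separation}
Let $\mathcal P_n$ be a set of at most $e^{Cn}$ non-zero integer polynomials, of degree at most $Cn$ and with coefficients bounded by $e^{Cn}$. For real $y$ outside a set of Hausdorff dimension zero, $|P(y)|\ge\exp(-n^{1.58})$ for all large $n$ and all $P\in\mathcal P_n$.
\end{lemma}

\begin{proof}
For an integer polynomial $Q$, put $t(Q)=\deg Q+\log M(Q)$, where $M$ is the Mahler measure. There are at most $e^{Ct^2}$ polynomials with $t(Q)\le t$. So, outside a set of dimension zero, $y$ has the following two properties. Its distance to the roots of any non-constant $Q$ is at least $\exp(-C_yt(Q)^{2.1})$. For large $n$, its distance to the roots of any $P\in\mathcal P_n$ is at least $e^{-Y}$, where $Y=n^{1.05}$.

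Let $Q$ be a non-constant irreducible factor of such a $P$, and put $t=t(Q)$. Order its roots $\alpha_j$ by increasing distance from $y$, and put $\ell_j=\log^+(1/|y-\alpha_j|)$. For $i<j$,
$$|\alpha_i-\alpha_j|\le2\max(1,|\alpha_i|)\max(1,|\alpha_j|)e^{-\ell_j}.$$
The discriminant of $Q$ is a non-zero integer, so $\sum(j-1)\ell_j\le t^2$. With $k=\lceil t/\sqrt Y\rceil$, we get
$$-\log|Q(y)|\le\sum\ell_j\le k\ell_1+t^2/k\le\ell_1+2t\sqrt Y.$$
Moreover $\ell_1\le\min(Y,C_yt^{2.1})\le C_y\,t\,n^{0.55}$. Since $t$ is additive and $t(P)\le Cn$, summing over the factors gives $-\log|P(y)|\le C_y'n^{1.55}$.
\end{proof}

\subsection{The dimension formula}

\begin{theorem}\label{Thm:dimension}
Suppose that for all large $n$, any two products $g\neq\pm g'$ of length $n$ satisfy $\|g^{-1}g'\pm\Id\|\ge\exp(-n^{1.6})$ for both signs. Then $d=\min(1,h/2L)$.
\end{theorem}

If the formula fails, a block of length $n$ hides entropy at very small scales. We arrange many blocks so that this entropy appears at one common scale. The random dilations between the blocks prevent cancellations, and $\nu$ gains dimension.

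\begin{proof}
By \eqref{Eq:upper}, we may assume for contradiction that $d<1$ and $2Ld<h$. Fix $\beta\in(0,L)$ with $4\beta<h-2Ld$. Below, $n$ is large, and the terms $o(n)$ are deterministic.

\smallskip
\noindent\emph{Step 1: hidden entropy.}
Cut $\PSL_2(\R)$ into cells of unit size for a left-invariant metric, and subdivide them dyadically in exponential coordinates. This gives nested partitions $\D_s$, $s\ge0$, into cells of diameter at most $Ce^{-s}$. A ball of radius $e^{-s}$ meets at most $C$ cells of $\D_s$, and a cell of $\D_0$ contains at most $Ce^{3s}$ of them.

By \eqref{Eq:shadow}, with probability tending to $1$, knowing $w_nx'$ up to $e^{-2Ln}$ confines $w_n$ to a ball of radius $o(n)$. Hence $H(w_n,\D_0)\le(2Ld+o(1))n$. The partition $\D_{2n^{1.6}}$ separates the values of $\pm w_n$, and $H(\pm w_n)\ge hn$. Therefore
\begin{equation}\label{Eq:hidden}
H(w_n,\D_{2n^{1.6}}\mid\D_{\beta n})\ge\beta n.
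\end{equation}

Put $m=\lfloor\beta n/8L\rfloor$ and $M=\lceil n^{0.65}\rceil$. For a small constant $\eta>0$, put
$$k=\lfloor\eta n\rfloor,\qquad j=\lfloor(1-d)k/3\rfloor,\qquad W=2Lk,\qquad W'=2Lj.$$
We fix $\eta$ so small that $W\le Lm$, $W\le c_0m$ and $W'\le\beta n/2$. Write a random word as
$$w=B_1U_1B_2U_2\cdots B_MU_MV,$$
where the $B_i$ have length $n$, the $U_i$ have length $m$, and $V$ has a length in $[m,2m+n)$. Let $n_i$ be the number of letters after $B_i$, and put $s_i=2Ln_i$.

As the length of $V$ varies, the $n_i$ take each integer value in $[2m,2m+M(n+m))$ once. By \eqref{Eq:hidden} and telescoping, we can choose this length so that
\begin{equation}\label{Eq:windows}
\sum_iH(w_n,\D_{s_i+W'}\mid\D_{s_i})\ge\frac{j\beta n}{n+m}\ge\frac{\beta j}2.
\end{equation}
The total length $N$ of $w$ is $O(n^{1.65})$.

\smallskip
\noindent\emph{Step 2: two copies.}
Let $x$ have law $\nu$ and be independent of $w$. Let $\mathcal G$ be generated by $V$, the $U_i$, and the cells $\D_{s_i}(B_i)$. Let $(\tilde w,\tilde x)$ be a conditionally independent copy of $(w,x)$ given $\mathcal G$. The pairs $(B_i,\tilde B_i)$, the $U_i$, $V$, $x$ and $\tilde x$ are then independent. We choose signs so that $E_i=\tilde B_i^{-1}B_i-\Id$ satisfies $\|E_i\|\le Ce^{-s_i}$.

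The variables $\iota_i=-\log\Prob\big(\|E_i\|\le e^{-s_i-W'}\mid B_i\big)$ are independent and lie in $[0,Cn]$. A ball meets boundedly many cells of its own size, so Jensen's inequality gives $\E\iota_i\ge H(w_n,\D_{s_i+W'}\mid\D_{s_i})-C$. By \eqref{Eq:windows}, $\sum\E\iota_i\ge\beta j/3$. By the Paley--Zygmund inequality, $\sum\iota_i\ge\beta j/6$ has probability at least $4c_1>0$, with $c_1$ independent of $n$.

For a small $\eps>0$, let $\mathcal A$ be the event that:
\begin{enumerate}
\item[(A1)] $\sum\iota_i\ge\beta j/6$;
\item[(A2)] every subword of $w$ of length $t$ has norm at most $e^{Lt+n^{0.9}}$, and every suffix $T$ of length $t$ satisfies $\|Tx\|\ge e^{Lt-n^{0.9}}$;
\item[(A3)] $\nu(B(x,e^{-W}))\le e^{-(d-\eps)W}$.
\end{enumerate}
By \eqref{Eq:LD} and Lemma \ref{Lem:Poisson}(iii), $\Prob(\mathcal A)\ge2c_1$. Let $\tilde{\mathcal A}$ be the same event for the copy, and put $D=\det(wx,\tilde w\tilde x)$. We claim that, for some $c_2>0$ independent of $n$,
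\begin{equation}\label{Eq:collision}
\Prob\big(\mathcal A\cap\tilde{\mathcal A}\cap\{|D|\le e^{-W+o(n)}\}\big)\le e^{-(d+4c_2)W}.
\end{equation}

\smallskip
\noindent\emph{Step 3: proof of the claim.}
Let $T_i$ be the suffix of $w$ after $B_i$, and write $T_ix=U_iy_i$. Put
$$P_i=B_1U_1\cdots B_i,\qquad K_i=\tilde P_i^{-1}P_i-\Id,\qquad Q_i(v)=\det(K_iv,v),\qquad D_i=\det(y_i,\tilde y_i).$$
None of $K_i$, $y_i$, $\tilde y_i$ depends on $U_i$. With $K_0=0$, we have
\begin{equation}\label{Eq:telescope}
K_i=E_i+\tilde B_i^{-1}U_{i-1}^{-1}K_{i-1}U_{i-1}B_i,\qquad \tilde T_i^{-1}T_i-\Id=\sum_{l>i}\tilde T_l^{-1}E_lT_l,
\end{equation}
where the second identity also holds for $T_0=w$. On $\mathcal A\cap\tilde{\mathcal A}$, it follows that
\begin{equation}\label{Eq:close}
\|K_i\|\le e^{-s_i+o(n)},\qquad|D_i|\le e^{o(n)},\qquad\|\tilde w^{-1}w\|\le e^{o(n)}.
\end{equation}
The bounds on $K_i$ and $\tilde w^{-1}w$ use only the upper bounds in (A2).

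Now $D=D_i+\det(K_iU_iy_i,U_i\tilde y_i)$. Decompose $\tilde y_i$ into $\alpha_iy_i$ and an orthogonal vector, which has norm $|D_i|/\|y_i\|$. Both $y_i$ and $\tilde y_i$ have norm $e^{L(n_i-m)+o(n)}$, and $n_i\ge2m$, so $|\alpha_i|=e^{o(n)}$. The orthogonal vector contributes at most $|D_i|\|K_i\|\|U_i\|^2\le e^{-2Lm+o(n)}$. Hence, on the event in \eqref{Eq:collision}, for every $i$,
\begin{equation}\label{Eq:affine}
|Q_i(U_iy_i)+D_i/\alpha_i|\le e^{-W+o(n)}.
\end{equation}

\underline{First case:} $|Q_i(U_iy_i)|\ge e^{-2W'}$ for some $i$. Condition on everything except $U_i$. By \eqref{Eq:affine} and Lemma \ref{Lem:slope}(ii), the probability of this case is at most
$$Me^{-W+2W'+o(n)}\le e^{-dW-W'+o(n)}.$$

\underline{Second case:} $|Q_i(U_iy_i)|<e^{-2W'}$ for all $i$. Suppose that $\|E_i\|>e^{-s_i-W'}$ for some $i$. By \eqref{Eq:telescope}, $\|K_l\|\ge e^{-s_l-W'-o(n)}$ for $l=i$ or $l=i-1$. Since $K_l$ is small and $\det(\Id+K_l)=1$, the norm of $Q_l$ is comparable to that of $K_l$. Also $\|U_ly_l\|^2\ge e^{s_l-o(n)}$. Thus one of two events occurs:
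\begin{itemize}
\item (A1) holds and $\|E_i\|\le e^{-s_i-W'}$ for all $i$;
\item for some $l$, $Q_l\neq0$ and $|Q_l(U_ly_l)|\le e^{-W'/2}\|Q_l\|\|U_ly_l\|^2$.
\end{itemize}
The first has probability at most $e^{-\beta j/6}$, by definition of $\iota_i$. The second has probability at most $CM(e^{-\kappa W'/4}+e^{-cm})$, by Lemma \ref{Lem:slope}(i).

Neither event involves $\tilde x$. By \eqref{Eq:close}, the bound on $D$ confines $\tilde x$ to an arc of length $e^{-W+o(n)}$ around $\tilde w^{-1}wx$. By (A3) for $\tilde x$, this gives an additional factor $e^{-(d-\eps)W+o(n)}$. Taking $\eps$ small proves \eqref{Eq:collision}.

\smallskip
\noindent\emph{Step 4: contradiction.}
Write $x=gx'$, where $g$ is the product of the $k$ letters following $w$. For an arbitrary probability measure $\lambda$, consider
$$\Xi=\log u_\lambda(wg)-\log u_\lambda(w).$$
Choose, as a function of $\mathcal G$, a word $\bar w$ compatible with $\mathcal G$ that satisfies the upper bounds in (A2), whenever one exists. On $\mathcal A$ we have $\|\bar w^{-1}w\|\le e^{o(n)}$, as in \eqref{Eq:close}. Put $r=e^{-W}$ and $\xi=\bar w^{-1}wx\in\RP$. By (P1), (P2) and \eqref{Eq:LD}, on $\mathcal A$ and outside probability $o(1)$,
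$$\Xi=\log P_r\lambda_{\bar w}(\xi)+o(n).$$

Let $\pi$ be the conditional law of $\xi$ given $\mathcal G$, restricted to $\mathcal A$. Take the arcs $J$ and numbers $p_J$ of (P3) for $\lambda_{\bar w}$. By \eqref{Eq:collision}, $\E\sum_J\pi(J)^2\le r^{d+4c_2}$. At most $Cr^{-d-2c_2}$ arcs have $p_J\ge r^{d+2c_2}$. By Cauchy--Schwarz, their expected $\pi$-mass is at most $Cr^{c_2}$. So, with probability at least $c_1$,
$$\Xi\le(1-d-2c_2)W+o(n)=(\gamma-4Lc_2)k+o(n).$$
On the other hand, $\Xi\le Ck$ always, and $\Xi\le(\gamma+o(1))k$ with probability $1-o(1)$ by Lemma \ref{Lem:Poisson}(i). Therefore $\E\,\Xi\le(\gamma-c_3)k$ for some $c_3>0$, all large $n$ and all $\lambda$.

Fix such an $n$ and put $a_t=\E\log u_\nu(w_t)$. By (P1), $a_{t+N+k}-a_{t+N}\le(\gamma-c_3)k$ for every $t\ge0$. This contradicts Lemma \ref{Lem:Poisson}(ii).
\end{proof}

\begin{coro}\label{Coro:dimension}
For any family, $\dim\nu_y=\min(1,h/2L(y))$ for all $y\in I$ outside a set of Hausdorff dimension zero.
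\end{coro}

\begin{proof}
If $y$ is transcendental, specializing at $y$ preserves the entropy. Apply Lemma \ref{Lem:separation} to the non-zero entries of $A(w)^{-1}A(w')\pm\Id$, for words of length $n$, after clearing denominators. Then apply Theorem \ref{Thm:dimension}.
\end{proof}

\section{Sums of two Furstenberg measures}\label{Sec:sums}

Write $\nu^+=\nu$, and let $\nu^-$ be the stationary measure of the transposed matrices. The transposed walk has the same $L$ and $h$.

Fix a smooth radial function $\psi\ge0$, supported in the unit disk of $\C$, with $\int_\R\psi=1$. For a measurable $\omega:\R\to[-1,1]$, put
$$\psi_\delta(z)=\delta^{-1}\psi(z/\delta),\qquad\Psi_\delta=\psi_\delta-\psi_{\delta/2},\qquad\Theta_{\omega,\delta}(z)=\int_\R\omega(x)\Psi_\delta(z-x)\,dx.$$
The function $\Theta_{\omega,\delta}$ is supported within $\delta$ of the support of $\omega$. Its derivatives of order $i\le2$ are bounded by $C\delta^{-i}$.

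A \emph{chart of scale} $b>0$ is a map $\Phi(v)=\langle f',v\rangle/\langle f,v\rangle$ on $\RP$, with $\|f\|=1$ and $|\det(f,f')|=b$. It is a constant plus $\pm b$ times the tangent of the angle from $f$ to $v$. For $g\in\SL_2(\R)$, the chart $\Phi\circ g$ has scale $b/\|g^Tf\|^2$.

\begin{proposition}\label{Prop:smoothing}
Suppose that $\dim\nu^\pm>\frac12$, and let $x^\pm$ be independent with laws $\nu^\pm$. There is $\alpha>0$ such that, for all $\delta<\alpha$, all $\omega$, and all charts $\Phi^\pm$ with scales in $[\delta^{0.95},\delta^{0.85}]$,
$$\big|\E\,\Theta_{\omega,\delta}\big(\Phi^+(x^+)+\Phi^-(x^-)\big)\big|\le\delta^\alpha.$$
\end{proposition}

We zoom in until both terms are slightly larger than $\delta$, and then average over their relative size.

\begin{proof}
Fix $d'$ with $\frac12<d'<\dim\nu^\pm$. Put $\Lambda=\delta^{-\eta}$, for a small constant $\eta\le0.01$, and let $\eps>0$ be small. The constants in $O(\eps)$ do not depend on $\eps$. We may discard events of probability at most $\delta^c$, where $c$ may depend on $\eps$ and $\eta$. Let $b^\pm$ be the two scales, and let $f$ be the vector in the denominator of $\Phi^+$.

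\smallskip
\noindent\emph{Linearization.}
Write $x^-=U_0y^-$, where $U_0$ has length $n_0$ with $b^-e^{-2Ln_0}\asymp\delta\Lambda$. Then $\Phi^-(x^-)=a^-+\delta\Lambda s^-t^-$. Here $a^-$ and $s^-$ depend only on $U_0$, and $t^-$ is the tangent of the angle between $y^-$ and a direction depending on $U_0$.

Write $x^+=U_1U_2y^+$, with lengths $n_1,n_2$ such that $e^{2Ln_2}\asymp\Lambda^2$ and $b^+e^{-2L(n_1+n_2)}\asymp\delta\Lambda$. Note that $2Ln_1\ge0.01\log(1/\delta)$. Put $\rho=\|U_2\|$ and $\se=\se(U_2)$. The vector $U_2y^+$ is parallel to $\se+\rho^{-2}t^+\se^\perp$, where $t^+$ is the tangent of the angle between $y^+$ and a direction depending on $U_2$. Hence
$$\Phi^+(x^+)=\Phi^+(U_1\se)+\frac{\delta\Lambda s^+t^+}{1+\rho^{-2}t^+\langle f,U_1\se^\perp\rangle/\langle f,U_1\se\rangle},\qquad\delta\Lambda s^+=\frac{\pm b^+}{\rho^2\langle f,U_1\se\rangle^2}.$$

By \eqref{Eq:LD} and \eqref{Eq:ball}, we may assume that $|s^\pm|=\Lambda^{O(\eps)}$, that $|t^\pm|\le\Lambda^\eps$, and that the denominator of the fraction containing $s^+t^+$ is $1+O(\Lambda^{-2+O(\eps)})$. Replacing this denominator by $1$ changes $\Theta_{\omega,\delta}$ by $O(\Lambda^{-1/2})$. By Lemma \ref{Lem:Poisson}(iii), we may also assume that $\nu^\pm(B(y^\pm,1/\Lambda))\le\Lambda^{-d'}$.

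Let $\lambda^\pm$ be the law of $t^\pm$ given $U_0,U_2$, restricted by these conditions on $y^\pm$. It does not depend on $U_1$. It gives mass at most $\Lambda^{-d'}$ to intervals of length $1/\Lambda$, so
\begin{equation}\label{Eq:energy}
\int_{|\xi|\le K\Lambda}|\hat\lambda^\pm(\xi)|^2d\xi\le CK\Lambda^{1-d'}\qquad(K\ge1).
\end{equation}

\smallskip
\noindent\emph{Averaging.}
Given $U_0,U_1,U_2$, the remaining expectation is bounded by the $L^1(\R)$-norm of the convolution of $\Psi_{1/\Lambda}$ with the dilates of $\lambda^\pm$ by $s^\pm$. This function is supported in an interval of length $\Lambda^{O(\eps)}$. By Cauchy--Schwarz and Plancherel, the square of its norm is at most
\begin{equation}\label{Eq:Plancherel}
\Lambda^{O(\eps)}\int|\hat\Psi_1(\xi/\Lambda)|^2\,|\hat\lambda^+(s^+\xi)|^2\,|\hat\lambda^-(s^-\xi)|^2\,d\xi.
\end{equation}
The range $|\xi|>\Lambda^{1+\eps}$ is negligible, because $\hat\Psi_1$ decays rapidly.

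We now average over $U_1$. If $\eta$ is small, Lemma \ref{Lem:slope}(ii) with $Q=\langle f,\cdot\rangle^2$ shows that $\log|s^+|$ lies in any given interval of length $\Lambda^{-3}$ with probability at most $C\Lambda^{-3}$. On such an interval, $|\hat\lambda^+(s^+\xi)|^2$ varies by at most $\Lambda^{-1}$. By \eqref{Eq:energy}, its average over the range $|s^+|=\Lambda^{O(\eps)}$ is therefore at most
$$\Lambda^{1-d'+O(\eps)}/|\xi|+C\Lambda^{-1}.$$
Since $\hat\Psi_1(0)=0$, we have $|\hat\Psi_1(\xi/\Lambda)|^2\le C\min(1,|\xi|/\Lambda)$. Using \eqref{Eq:energy} for $\lambda^-$, the average of \eqref{Eq:Plancherel} is at most $\Lambda^{1-2d'+O(\eps)}$. This is a positive power of $\delta$ for small $\eps$.
\end{proof}

\section{The distribution of half-turns}\label{Sec:half-turns}

We return to a family and let the parameter vary. We approximate $\m$ by the zeros of a trace, and then show that each zero has the form treated in Proposition \ref{Prop:smoothing}. Fix $y_*\in I$ and put $L_*=L(y_*)$.

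\subsection{Uniform estimates}

\begin{lemma}\label{Lem:uniform}
For each $\eps>0$ there are a complex disk $D_\eps$ centered at $y_*$ and constants $C,c$ with the following property. For $z\in D_\eps$ and unit $u,v\in\C^2$, outside probability $Ce^{-cn}$,
$$\|A_z(w_n)\|\le e^{(L_*+\eps)n}\qquad\text{and}\qquad|u^TA_z(w_n)v|\ge e^{(L_*-\eps)n}.$$
\end{lemma}

\begin{proof}
Put $W=A_z(w_n)$. At $z=y_*$ and for one large $n$, the expectations of $\log\|W\|$, $\log\|Wv\|$ and $\log\|u^TW\|$ are all within $\eps n/20$ of $L_*n$. This follows from \eqref{Eq:LD}, taking real and imaginary parts of $u$ and $v$. The bounds persist, with $\eps/15$, on a small disk. Azuma's inequality then gives the upper bound for $\|W\|$ and lower bounds for $\|Wv\|$ and $\|u^TW\|$, for all lengths and with $\eps/7$.

Finally, write $W=\rho\,\se\sff^*+O(\rho^{-1})$ with $\rho=\|W\|$. This gives
$$|u^TWv|\ge\frac{\|u^TW\|\|Wv\|}{4\rho}-\rho^{-1}.\qedhere$$
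\end{proof}

Let $D_*$ be the disk corresponding to $\eps=L_*/100$, chosen relatively compact in $\C^*$. Apply the lemma to the first $\min(n,\lfloor(2\eps)^{-1}\log(1/\rho)\rfloor)$ letters, conditionally on the others. We obtain, uniformly on $D_*$ and for some $\kappa>0$,
\begin{equation}\label{Eq:uniform-ball}
\Prob\big(|u^TA_z(w_n)v|\le\rho\|A_z(w_n)v\|\big)\le C(\rho^\kappa+e^{-cn}).
\end{equation}
The same holds for the transposed family. In particular, the measures $\nu_y^\pm$ are uniformly H\"older for real $y\in D_*$.

\begin{lemma}\label{Lem:trace}
The function $L$ is H\"older on $D_*$. For every smooth $\Theta$ supported in $D_*$,
$$\int\Theta\,d\m=\frac1n\,\E\sum_{\tr A_z(w_n)=0}\Theta(z)+O\big(e^{-cn}\|\Delta\Theta\|_\infty\big).$$
Zeros are counted with multiplicity, and the sum is empty if the trace vanishes identically.
\end{lemma}

\begin{proof}
Put $L_n(z)=\E\log\|A_z(w_{n+1})e_1\|-\E\log\|A_z(w_n)e_1\|$. For $W\in\SL_2(\C)$ and unit $v,v'$,
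\begin{equation}\label{Eq:contraction}
\dist(Wv,Wv')\le(\|Wv\|\|Wv'\|)^{-1}.
\end{equation}
By Lemma \ref{Lem:uniform}, $|L_{n'}-L_n|\le Ce^{-cn}$ for $n'>n$. The limit is $L$, since \eqref{Eq:uniform-ball} for the transposed family gives $\E\log\|A_z(w_n)e_1\|=\E\log\|A_z(w_n)\|+O(1)$. As $L_n$ is $e^{Cn}$-Lipschitz, $L$ is H\"older.

Fix $z$ and write $A_z(w_n)=g_1\cdots g_n$. Replace the second half of this product by its rank one approximation, and apply Lemma \ref{Lem:uniform} to the first half. This shows that $|\tr|\ge e^{0.9L_*n}$ outside probability $Ce^{-cn}$.

Let $\varrho$ be the spectral radius and $v$ a corresponding eigenvector. With $v_i=g_{i+1}\cdots g_nv$, we have $\log\varrho=\sum_i\log(\|g_iv_i\|/\|v_i\|)$. The product $W_i=g_{i+1}\cdots g_ng_1\cdots g_{i-1}$ is independent of $g_i$, and it sends $g_iv_i$ to a multiple of $v_i$ of norm $\varrho\|v_i\|$. By \eqref{Eq:contraction}, $\dist(v_i,W_ie_1)\le Ce^{-L_*n}$ outside probability $Ce^{-cn}$. Thus $\frac1n\E\log\varrho=L+O(e^{-cn})$.

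On the good event, $\log|\tr|-\log\varrho=O(e^{-cn})$. The bad event contributes $O(e^{-cn})$ in $L^1(D_*)$ by Cauchy--Schwarz. Indeed, a non-zero trace has degree $O(n)$ and Mahler measure $e^{O(n)}$, so $\log|\tr|$ has norm $O(n)$ in $L^2(D_*)$. We conclude by integrating against $\Delta\Theta/2\pi$.
\end{proof}

\subsection{Locating the fold}
Let $Y_\alpha$ be the set of $y\in I$ such that $\nu_y^\pm$ satisfy the conclusion of Proposition \ref{Prop:smoothing} with the constant $\alpha$.

\begin{proposition}\label{Prop:main}
For every $\alpha>0$ there are a compact neighborhood $J\subset I$ of $y_*$ and $c>0$ with the following property. If $\delta$ is small and $\omega$ is supported within $\delta$ of $J\cap\overline{Y_\alpha}$, then $\big|\int\Theta_{\omega,\delta}\,d\m\big|\le\delta^c$.
\end{proposition}

\begin{proof}
Put $\ell=\log(1/\delta)$. Let $\eps>0$ be small, and choose $J$ inside $D_{\eps/2}\cap D_*$. The constants in $O(\eps)$ do not depend on $\eps$, and $\delta$ is small in terms of $\eps$. Put $k=\lfloor\eps\ell\rfloor$.

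Let $n=Rk$ be the least multiple of $k$ larger than $C_0\ell$. Here $C_0\ge10/L_*$ is independent of $\eps$, and so large that the error in Lemma \ref{Lem:trace} is $O(\delta)$. It suffices to bound the expected sum of $\Theta_{\omega,\delta}$ over the zeros of the trace by a power of $\delta$. Factors polynomial in $\ell$ are harmless. There are at most $Cn$ zeros, so events of probability $\delta^c$ can be discarded.

We view $w_n$ as a cyclic word, cut into blocks $b_1,\dots,b_R$ of length $k$, and we identify words with their matrices. Cover the $\delta$-neighborhood of $J$ by consecutive intervals $J_p$ of length $\delta^{C_1\eps}$ and center $y_p$. Let $D_p$ be the disk of radius $10|J_p|$ around $y_p$. We choose $C_1$, independently of $\eps$, so that the entries of words of length at most $2k$ vary by at most $1$ on $D_p$. Let $\Theta_p$ be the function associated to $\omega\mathbf 1_{J_p}$, so that $\Theta_{\omega,\delta}=\sum\Theta_p$.

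\smallskip
\noindent\emph{Step 1: there is at most one fold.}
For a word $u$, write $a_u=u_{11}$, $\xi_u=u_{21}/u_{11}$ and $\zeta_u=u_{12}/u_{11}$. Say that the junction $i$ is \emph{good} at a real point if, at this point:
\begin{itemize}
\item $b_i$ and $b_{i+1}$ have Hilbert--Schmidt norm at most $e^{(L_*+\eps)k}$;
\item $|a_{b_i}|,|a_{b_{i+1}}|\ge e^{(L_*-\eps)k}$ and $|a_{b_ib_{i+1}}|\ge e^{2(L_*-\eps)k}$.
\end{itemize}
At each $y_p$, a junction is bad with probability at most $Ce^{-ck}$. The conditions are polynomial inequalities of degree $O(k)$. So the indices $p$ at which a junction is bad form $O(k)$ runs of consecutive integers.

Two junctions with no common block are independent. If they are bad at the same $y_p$, then one of them is bad at the first point of a run of the other. This has probability at most $Cke^{-ck}$. Hence, on an event $\Omega_1$ of probability at least $1-\delta^c$, the set of bad junctions at each $y_p$ is empty, or $\{i\}$, or $\{i,i+1\}$.

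\smallskip
\noindent\emph{Step 2: products without a fold.}
A direct computation gives
\begin{equation}\label{Eq:product}
a_{uv}=a_ua_v(1+\zeta_u\xi_v),\qquad\xi_{uv}-\xi_u=\frac{\xi_v}{a_u^2(1+\zeta_u\xi_v)}=\frac{\xi_va_v}{a_ua_{uv}}.
\end{equation}
Let $u$ consist of $s\ge2$ consecutive blocks whose inner junctions are good at $y_p$. Then, on $D_p$,
\begin{equation}\label{Eq:chain}
|a_u|=e^{L_*sk}\delta^{O(\eps)},\qquad|\xi_u|\le\delta^{-O(\eps)},\qquad|\xi_u-\xi_{u'}|\le e^{-2L_*s'k}\delta^{-O(\eps)},
\end{equation}
where $u'$ is the prefix of $s'$ blocks. The same holds for $\zeta$ and suffixes.

Indeed, consecutive blocks $b,b'$ satisfy $|\zeta_b|,|\xi_{b'}|\le Ce^{2\eps k}$ and $|1+\zeta_b\xi_{b'}|\ge ce^{-4\eps k}$. Adding blocks on the left, \eqref{Eq:product} shows by induction that $\xi_u$ stays within $e^{-L_*k}$ of the value for the first block. Each new factor $|1+\zeta\xi|$ is then $e^{O(\eps k)}$. Since $sk=O(\ell)$, the estimates \eqref{Eq:chain} follow from \eqref{Eq:product}.

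We have $\tr u=a_u(1+\zeta_u\xi_u)+a_u^{-1}$. So, if all junctions are good at $y_p$, the same argument shows that the trace of $w_n$ has no zero in $D_p$.

\smallskip
\noindent\emph{Step 3: the core.}
Fix $i$. Put $M=b_ib_{i+1}b_{i+2}$, and let $Z=b_{i+3}\cdots b_{i-1}$ be the rest of the cyclic word. Let $X_s$ and $Y_s$ be the first and the last $s$ blocks of $Z$. Define
$$G(\zeta,\xi)=(1,\zeta)\,M\binom1\xi,\qquad g_s=G(\zeta_{Y_s},\xi_{X_s})=\frac{a_{Y_sMX_s}}{a_{Y_s}a_{X_s}},$$
$$g=\frac{\tr(MZ)}{a_Z}=G(\zeta_Z,\xi_Z)+M_{22}a_Z^{-2}.$$
Thus $g_s$ is the determinant between the two points read from the fold. Put $\tau=\delta^{0.01}$, and choose $s_0<s_1$ with
$$e^{-2L_*s_0k}=\tau\delta^{O(\eps)},\qquad e^{-2L_*s_1k}=\delta^{0.9+O(\eps)}.$$
Write $X=X_{s_1}$, $Y=Y_{s_1}$ and $\bar g=g_{s_1}$. We call $YMX$ the \emph{core}.

Let $\mathcal K_{p,i}$ be the event that, at $y_p$, the junction $i$ is bad, the junction $i-1$ is good, and the inner junctions of $X$ and $Y$ are good. It depends only on the core. On $\Omega_1$, it holds for exactly one $i$ if there is a bad junction at $y_p$, and for none otherwise.

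On $\mathcal K_{p,i}$, the estimates \eqref{Eq:chain} give the first two of the following bounds on $D_p$. The third holds on $\mathcal K_{p,i}\cap\Omega_1$.
\begin{equation}\label{Eq:approx}
|\bar g|\le\delta^{-O(\eps)},\qquad|\bar g-g_{s_0}|\le\tau\delta^{-O(\eps)},\qquad|\bar g-g|\le\delta^{0.9-O(\eps)}.
\end{equation}
By Cauchy's formula, the same bounds hold for the first two derivatives on the half-size disk.

\smallskip
\noindent\emph{Step 4: tangencies are rare.}
Let $\mathcal T_{p,i}$ be the event that $\mathcal K_{p,i}$ holds and that some real $y$ with $|y-y_p|\le2|J_p|$ satisfies
$$|\bar g(y)|\le\tau^2,\qquad|\bar g'(y)|\le\tau.$$
We claim that $\Prob(\mathcal T_{p,i})\le\delta^{c_4}$, with $c_4$ independent of $\eps$.

For $0\le s'<s$, write $X_s=X_{s'}U$ and $u^T=e_1^TY_sMX_{s'}$. Then
$$|g_s|\ge\frac{|u^TUe_1|}{\|u\|\|Ue_1\|}\cdot\frac1{\|M\|\|X_{s'}\|^2}.$$
So, at a point determined by $Y_s$, $M$ and $X_{s'}$, estimate \eqref{Eq:uniform-ball} gives
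\begin{equation}\label{Eq:small}
\Prob\big(|g_s|\le\rho\mid Y_s,M,X_{s'}\big)\le C\big(\rho\|M\|\|X_{s'}\|^2\big)^\kappa+Ce^{-c(s-s')k}.
\end{equation}

First take $s'=0$ and $s=s_0$. At a fixed point, $\Prob(|g_{s_0}|\le\tau^{1/2})\le\delta^{2\kappa_1}$, for some $\kappa_1\in(0,0.01)$ independent of $\eps$. Outside probability $C\delta^{\kappa_1}$, we thus have $|g_{s_0}|>\tau^{1/2}$ on a grid of mesh $\delta^{\kappa_1}$.

By \eqref{Eq:approx}, a point $y$ as in $\mathcal T_{p,i}$ belongs to the set
$$\big\{y\in\R:\ |y-y_p|\le2|J_p|,\ \ |g_{s_0}(y)|,|g_{s_0}'(y)|\le\tau\delta^{-C\eps}\big\}.$$
This set has $O(\ell)$ components, and it avoids the grid. So each component has length at most $\delta^{\kappa_1}$. On it, $|\bar g'|\le\tau\delta^{-O(\eps)}$. At the left endpoint $y'$ of the component containing $y$, we therefore have
$$|\bar g(y')|\le\tau\delta^{\kappa_1-O(\eps)}.$$
The $O(\ell)$ candidates for $y'$ are determined by $Y_{s_0}$, $M$ and $X_{s_0}$. On $\mathcal K_{p,i}$ we have $\|M\|\|X_{s_0}\|^2\le\tau^{-1}\delta^{-O(\eps)}$. The claim follows from \eqref{Eq:small} with $s'=s_0$ and $s=s_1$.

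There are $\delta^{-O(\eps)}$ pairs $(p,i)$. For small $\eps$, the event $\Omega_2$ that no $\mathcal T_{p,i}$ occurs has probability at least $1-\delta^{c_4/2}$.

\smallskip
\noindent\emph{Step 5: the position of a zero.}
On $\mathcal K_{p,i}$, let $\mathcal Z_{p,i}$ be the set of real zeros $y_0$ of $\bar g$ with $|y_0-y_p|\le|J_p|$ and $|\bar g'(y_0)|>\tau$. It depends only on the core. Its points are zeros of $a_{YMX}$, which does not depend on $p$. So there are at most $CRn$ triples $(p,i,y_0)$.

We work on $\mathcal K_{p,i}\cap\Omega_1\cap\Omega_2$. By \eqref{Eq:approx} and Rouch\'e's theorem, the disk of radius $\tau^2$ around $y_0\in\mathcal Z_{p,i}$ contains exactly one zero of $\bar g$ and exactly one zero $z(y_0)$ of $g$. Moreover $|z(y_0)-y_0|\le\delta^{0.88}$.

Conversely, let $z$ be a zero of $g$ in the support of $\Theta_p$. Then $|\bar g(\mathrm{Re}\,z)|\le\delta^{0.8}$, so $|\bar g'(\mathrm{Re}\,z)|>\tau$ on $\Omega_2$. Hence $\bar g$ has a real zero $y_0$ within $\delta^{0.7}$ of $z$. By $\Omega_2$ again, $y_0\in\mathcal Z_{p,i}$, and so $z=z(y_0)$. Therefore, on $\Omega_1\cap\Omega_2$,
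\begin{equation}\label{Eq:sum}
\sum_{\tr A_z(w_n)=0}\Theta_{\omega,\delta}(z)=\sum_{p,i}\mathbf 1_{\mathcal K_{p,i}}\sum_{y_0\in\mathcal Z_{p,i}}\Theta_p(z(y_0)).
\end{equation}

If $y_0$ is farther than $\delta^{0.8}$ from $Y_\alpha$, its term vanishes and we remove it. Otherwise choose $y^*\in Y_\alpha$, as a function of the core, with $|y^*-y_0|\le2\delta^{0.8}$. By \eqref{Eq:approx}, $g-\bar g$ varies by at most $\delta^{1.6}$ between $z(y_0)$ and $y^*$. A Taylor expansion now gives
\begin{equation}\label{Eq:position}
z(y_0)=y_0-\frac{G_\xi\,(\xi_Z-\xi_X)+G_\zeta\,(\zeta_Z-\zeta_Y)}{\bar g'(y_0)}+O(\delta^{1.5}).
\end{equation}
The numerator is evaluated at $y^*$, and $G_\xi,G_\zeta$ are the partial derivatives of $G$ at $(\zeta_Y,\xi_X)$.

We have $|G_\xi|=\delta^{O(\eps)}$. Indeed, $G_\xi$ is the second entry of the row $(1,\zeta_Y)M$. This row has norm $\delta^{O(\eps)}$, and its product with $(1,\xi_X)^T$ is $\bar g(y^*)=O(\delta^{0.7})$. Similarly $|G_\zeta|=\delta^{O(\eps)}$. These bounds hold on all of $\mathcal K_{p,i}$.

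\smallskip
\noindent\emph{Step 6: two independent tails.}
Let $U$ be the $\lceil2\ell/(L_*k)\rceil$ blocks following $X$. All matrices are now evaluated at $y^*$. Put $x^+=Ux'$, where $x'$ is an auxiliary point with conditional law $\nu^+_{y^*}$ given $w_n$. Define $x^-$ in the same way, from the transposes of the blocks preceding $Y$ and an independent auxiliary point. The two groups of blocks are disjoint, by the choice of $C_0$. Given the core, $x^+$ and $x^-$ are therefore independent, with laws $\nu^\pm_{y^*}$.

On $\mathcal K_{p,i}\cap\Omega_1$, \eqref{Eq:chain} gives $|\xi_Z-\xi_{XU}|\le\delta^4$ and $|a_{XU}|^{-2}\le\delta^4$. If $t$ is the slope of $x'$, the slope of $Xx^+$ is
$$\xi_{XU}+a_{XU}^{-2}\big(t^{-1}+\zeta_{XU}\big)^{-1}.$$
By H\"older regularity, $|t^{-1}+\zeta_{XU}|\ge\delta$ outside probability $C\delta^\kappa$. So we may replace $\xi_Z$ in \eqref{Eq:position} by the slope of $Xx^+$, and likewise $\zeta_Z$ by the slope of $Y^Tx^-$. We obtain
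$$z(y_0)=\Phi^+(x^+)+\Phi^-(x^-)+O(\delta^{1.5}),$$
where $\Phi^\pm$ are charts that depend only on the core. The scale of $\Phi^+$ is
$$\frac{|G_\xi|}{|\bar g'(y_0)|\,\|e_1^TX\|^2}\in\big[\delta^{0.9+C\eps},\delta^{0.89-C\eps}\big]\subset\big[\delta^{0.95},\delta^{0.85}\big],$$
and the same holds for $\Phi^-$.

Since $\Theta_p$ is $C/\delta$-Lipschitz, the expectation of the left side of \eqref{Eq:sum} differs by at most $\delta^c$ from
$$\E\sum_{p,i}\mathbf 1_{\mathcal K_{p,i}}\sum_{y_0}\Theta_p\big(\Phi^+(x^+)+\Phi^-(x^-)\big).$$
This last expression no longer involves $\Omega_1$ or $\Omega_2$. Condition each term on its core. Since $y^*\in Y_\alpha$, its conditional expectation is at most $\delta^\alpha$ in absolute value. There are at most $CRn$ terms, which finishes the proof.
\end{proof}

\subsection{Absolute continuity}

\begin{theorem}\label{Thm:general}
For any family, the restriction of $\m$ to $\{y\in I:L(y)<h\}$ is absolutely continuous.
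\end{theorem}

\begin{proof}
Apply Corollary \ref{Coro:dimension} to the family and to its transpose. Outside a set of dimension zero, $L(y)<h$ implies $\dim\nu_y^\pm>\frac12$. Then $y\in Y_{1/j}$ for some integer $j$, by Proposition \ref{Prop:smoothing}. Since $L$ is H\"older, $\m$ gives disks of radius $r$ a mass $O(r^c)$, locally along $I$. So it gives no mass to sets of dimension zero.

By a countable covering and inner regularity, it remains to show that $\m(K)=0$ for every compact Lebesgue-null set $K\subset J\cap\overline{Y_\alpha}$, with $J$ as in Proposition \ref{Prop:main}.

Put $F_j(x)=\int\psi_{2^{-j}}(z-x)\,d\m(z)$, and let $K_j$ be the $2^{-j}$-neighborhood of $K$ in $\R$. Proposition \ref{Prop:main}, with $\omega=\mathbf 1_{K_j}\,\mathrm{sign}(F_j-F_{j+1})$, gives $\int_{K_j}|F_j-F_{j+1}|\le2^{-cj}$ for large $j$. The sets $K_j$ decrease, so for large $j_0<j$,
$$\m(K)\le\int_{K_j}F_j\le\int_{K_j}F_{j_0}+\sum_{i\ge j_0}2^{-ci}.$$
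The function $F_{j_0}$ is locally bounded and $|K_j|\to0$. Letting first $j\to\infty$ and then $j_0\to\infty$ gives $\m(K)=0$.
\end{proof}

\section{Two examples}\label{Sec:examples}

\subsection{Random positive $3$-braids}
By positivity, the inequality $L<h$ on the whole arc reduces to a computation in the undeformed modular group.

\begin{lemma}\label{Lem:entropy}
For the braid family with uniform probabilities, $L(3)<h$.
\end{lemma}

\begin{proof}
At $y=3$ the generators act as $T$ and $STS$, where $T(x)=x+1$ and $S(x)=-1/x$. Put $T'=TST$, so that $T'(x)=x/(x+1)$. Let $\varphi$ be the golden ratio and $p=1/\varphi$. Let $\lambda$ be the Bernoulli measure on $[0,\infty]$ satisfying $\lambda=p\,T\lambda+p^2\,T'\lambda$.

We claim that $\nu=\frac12(1+S)\lambda$ is the stationary measure. Since $TST'=S$, we have
$$T\lambda+TS\lambda=T\lambda+p\,T'\lambda+p^2S\lambda=p^{-1}\lambda+p^2S\lambda.$$
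Using $S\nu=\nu$ and $p^{-1}+p^2=2$, we get
$$\tfrac12(T\nu+STS\nu)=\tfrac14(1+S)(T\lambda+TS\lambda)=\nu.$$

The images of $[0,\infty]$ under words of length $j$ in $T,T'$ are Farey intervals. They have length at least $\varphi^{-2j}$ in $\RP$, because $\|T\|=\|T'\|=\varphi$. The entropy of $\lambda$ for this partition is $j(p+2p^2)\log\varphi=j(1+p^2)\log\varphi$. Hence $\dim\nu\ge(1+p^2)/2>\frac12$. Specialization does not increase entropy, so \eqref{Eq:upper} gives $h\ge2L(3)\dim\nu>L(3)$.
\end{proof}

\begin{theorem}\label{Thm:braids}
The restriction of $\nu_{\rm bif}$ to $\mathcal A_L$ is absolutely continuous with respect to arc length.
\end{theorem}

\begin{proof}
The potential of $\nu_{\rm bif}$ is bounded below, so there is no atom at $t=-1$. By complex conjugation, it suffices to consider $-t=e^{i\theta}$ with $0<\theta<\pi/3$.

Near these points, Lemma \ref{Lem:model} gives $\lambda(t)=L(y)+\frac12\log|t|$. Since $L$ is continuous and positive there, $\lambda(t)>\log^+|t|$ in a neighborhood of the arc. So $\nu_{\rm bif}$ coincides with $\m$ in the local coordinate $y$. By Lemmas \ref{Lem:positivity} and \ref{Lem:entropy}, $L(y)<h$ on all of $(\sqrt3,3)$. Theorem \ref{Thm:general} concludes.
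\end{proof}

\subsection{The Anderson--Bernoulli model}
Consider the discrete Schr\"odinger operator on $\ell^2(\Z)$ with i.i.d.\ potential equal to $\pm\mathsf v$ with equal probabilities. Its transfer matrices at energy $y$ are $\left(\begin{smallmatrix}y\mp\mathsf v&-1\\1&0\end{smallmatrix}\right)$.

\begin{coro}
If $\mathsf v\neq0$ is rational, the density of states is absolutely continuous on $\{L<\log2\}$. If moreover $|\mathsf v|$ is small enough, it is absolutely continuous on $\R$.
\end{coro}

\begin{proof}
The family is non-elementary at all real energies, and $\m$ is the density of states by the Thouless formula \cite{BL}. It has no atom at $0$. A product of transfer matrices determines its factors, through the continued fraction expansion in $y$ of its first column. So $h=\log2$, and Theorem \ref{Thm:general} applies.

For $\mathsf v=0$ and $|y|\le2$, products of length $n$ have norm $O(n)$. Fix a large $n$ in the inequality $L\le\frac1n\E\log\|A_y(w_n)\|$. By continuity, $L<\log2$ on the whole spectrum when $|\mathsf v|$ is small.
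\end{proof}

\begin{question}
The proof gives no pointwise information on the density of $\nu_{\rm bif}$ on $\mathcal A_L$. Is it bounded? How does it behave at the points $-t=e^{2\pi i/m}$, $m\ge7$, where the deformed modular group is the $(2,3,m)$ triangle group?
\end{question}

\end{document}
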